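\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{Exponentially Reliable Decoding of LDPC Codes via Belief Propagation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the block error probability of belief propagation decoding for low-density parity-check codes.
In the 1963 monograph that developed these codes and this decoder, Gallager hypothesized that the error probability falls exponentially with the block length $n$, using logarithmically many iterations.
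Analyses that treat the code as a tree stop at $\exp(-n^{\beta})$ with $\beta<1$.
Beyond the erasure channel, the exponential bounds known to us require a different decoder, or clipped messages together with large degrees.

We prove Gallager's hypothesis for the unmodified decoder on random $(j,k)$-regular codes, for all $k>j\geq 3$ and at every noise level below the belief propagation threshold.
The result covers the Gaussian channel and every symmetric channel with finitely many outputs.
It continues to hold when an adversary corrupts a small constant fraction of the received word.
The same method shows that belief propagation corrects a linear number of worst-case errors, and that it achieves capacity with a positive error exponent on spatially coupled codes.
Our proof resembles the contraction argument of Hopkins and Li, which splits one adversary into many local ones, but works on graphs with cycles rather than broadcast trees.
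\end{abstract}

\tableofcontents

\newpage

\section{Introduction}

Belief propagation (BP) is the decoder that made low-density parity-check (LDPC) codes practical.
It computes the posterior distribution of each transmitted bit as though the graph of parity checks were a tree.
The graph is not a tree, and in practice the decoder keeps running long after its messages have travelled around cycles.

How often does it fail?
Can it withstand errors that are not random?
For bit flipping and for linear programming, both questions have good answers on expander graphs.
Much less is known about BP itself.

\begin{definition}[LDPC codes and belief propagation]\label{def:bp}
A \emph{Tanner graph} is a bipartite multigraph between $n$ \emph{variables} and a set of \emph{checks}.
Its code consists of the $x\in\{0,1\}^n$ whose sum over the edges at each check is even.
The \emph{$(j,k)$-regular ensemble} gives each variable $j$ sockets and each check $k$ sockets, and matches the sockets uniformly at random.

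A codeword $x$ is sent through a binary-input memoryless symmetric channel, and the decoder receives the log-likelihood ratio $L_v$ of each output.
For an edge $e$, let $v(e)$ be its variable, let $N(e)$ be the set of other edges at that variable, and let $I(e)$ be the set of other edges at its check.
BP sets $m_0(e)=L_{v(e)}$ and iterates
\begin{equation}\label{eq:bp}
u_t(f)=2\tanh^{-1}\prod_{e'\in I(f)}\tanh\frac{m_t(e')}{2},
\qquad
m_{t+1}(e)=L_{v(e)}+\sum_{f\in N(e)}u_t(f).
\end{equation}
It is \emph{correct at time $t$} if $(-1)^{x_v}\big(L_v+\sum_{f:\,v(f)=v}u_t(f)\big)>0$ for every variable $v$.
\end{definition}

Two facts frame the problem.
\begin{enumerate}
\item For any fixed $t$, almost every message is computed on a tree, and its law is given by a recursion called density evolution \cite{RU01}.
The channel is \emph{below threshold} if the error probability in this recursion tends to zero as $t\to\infty$.
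For the $(3,6)$ ensemble on the binary symmetric channel, the threshold is a crossover probability of about $0.084$.
\item Below threshold, the error probability on the tree decays like $\exp(-\Theta((j-1)^t))$.
But the tree has $((j-1)(k-1))^t$ leaves, and it must fit inside the graph.
So this analysis gives at best $\exp(-n^{\beta})$ for some $\beta<1$ \cite{Gal63,LTZC05}.
\end{enumerate}

Gallager proved a bound of the second kind.
He hypothesized that the true error probability is exponentially small in $n$, and that the number of iterations needed grows logarithmically \cite[Chapter~1]{Gal63}.
A proof has to control BP after its messages have become dependent.
We do this by handing the dependence to an adversary, in the spirit of the work of Hopkins and Li \cite{HL24} on adversarially robust inference on trees.

\paragraph{Organization}
Section~\ref{sec:results} states the results, and Section~\ref{sec:versus} explains why error exponents lead to a question about adversaries.
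Section~\ref{sec:related} describes earlier work, and Section~\ref{sec:overview} outlines the proofs.

\subsection{Results}\label{sec:results}

Let $L$ denote the log-likelihood ratio of one channel output when $0$ is sent.
We call the channel \emph{tame} if $L$ is bounded below, or if $\EE e^{s|L|}<\infty$ for some $s>0$.
Every symmetric channel with finitely many outputs satisfies the first condition.
The additive white Gaussian noise channel satisfies the second.
On top of the channel noise we allow worst-case corruptions.

\begin{definition}[$(\alpha,\Lambda)$-adversary]
An $(\alpha,\Lambda)$-adversary sees the graph, the codeword and the channel output.
It chooses at most $\alpha n$ variables and overwrites their log-likelihood ratios with arbitrary values in $[-\Lambda,\Lambda]$.
\end{definition}

On the binary symmetric channel, with a suitable $\Lambda$, such an adversary can flip any $\alpha n$ received bits.

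\begin{theorem}[Main theorem, proof in Section~\ref{sec:unclipped}]\label{thm:main}
Fix $k>j\geq 3$, a tame channel below the threshold of the $(j,k)$-regular ensemble, and $\Lambda>0$.
There are $c,\alpha,C>0$ such that a graph from the ensemble has the following property with probability $1-o(1)$.
For every codeword and every $(\alpha,\Lambda)$-adversary,
\[
\PP\big[\text{BP is correct at every time } t\geq C\log n\big]\geq 1-e^{-cn},
\]
where the probability is over the channel noise.
\end{theorem}

The case of an adversary who does nothing is Gallager's hypothesis.
The decoder is exactly \eqref{eq:bp}, with no clipping, damping or post-processing.
Up to the constants, neither the error bound nor the number of iterations can be improved, and the condition $j\geq 3$ is necessary (Proposition~\ref{prop:lower}).

The same proof handles purely adversarial errors.
It also applies to the \emph{min-sum} decoder, in which $u_t(f)$ has the same sign as in \eqref{eq:bp} and has magnitude $\min_{e'\in I(f)}|m_t(e')|$.

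\begin{theorem}[Proof in Section~\ref{sec:unclipped}]\label{thm:worst}
Fix $k>j\geq 3$, and let the decoder use the log-likelihood ratios of a binary symmetric channel whose crossover probability $q\in(0,1/2)$ is below threshold.
There are $\alpha,C>0$ such that, with probability $1-o(1)$ over the $(j,k)$-regular ensemble, BP is correct at all times $t\geq C\log n$ for every pattern of at most $\alpha n$ errors.
The same holds for min-sum.
\end{theorem}

When $j=3$, neither the bit-flipping decoder nor Gallager's decoder~A corrects a linear number of errors \cite{CV09}.

Decoders built in hardware keep their messages bounded.
\emph{$(A,K)$-clipped BP} truncates each $L_v$ to $[-A,A]$ and each $m_t(e)$ to $[-K,K]$.
For this decoder we can also treat irregular ensembles, in which the degrees follow fixed distributions of bounded support.
Burshtein and Miller \cite{BM01} analyzed clipped BP when all variable degrees are at least six.
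We bring this down to three.

\begin{theorem}[Proof in Section~\ref{sec:clipped}]\label{thm:clipped}
Fix an irregular ensemble whose variable degrees are all at least $3$, and any symmetric channel below its (unclipped) threshold.
There is $A_0$ such that, for all $A\geq A_0$ and $K\geq 4A$, the conclusion of Theorem~\ref{thm:main} holds for $(A,K)$-clipped BP, even with $\Lambda=\infty$.
\end{theorem}

Our proofs also cover spatially coupled ensembles, whose thresholds approach capacity \cite{KRU13}.

\begin{corollary}[Proof in Appendix~\ref{sec:deferred}]\label{cor:capacity}
For every symmetric channel with finitely many outputs and every $R$ below its capacity, there is a family of bounded-degree LDPC codes of rate at least $R$ on which BP has block error probability $e^{-\Omega(n)}$ after $O(\log n)$ iterations.
For clipped BP this holds on every symmetric channel.
\end{corollary}

\paragraph{Open question: unclipped messages on irregular graphs}
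Our analysis of the unclipped decoder uses the fact that, when all variables have the same degree, all messages grow at the same rate.
We do not know whether Theorem~\ref{thm:main} holds for irregular variable degrees, or for channels that are not tame.
The constants $c$ and $\alpha$ that we obtain are very small, and the true error exponent of BP remains unknown.

\subsection{Error Exponents versus Adversarial Robustness}\label{sec:versus}

Gallager's question mentions no adversary, but one is implicit in it.

\paragraph{Background: concentration of measure}
Consider any decoder on the binary symmetric channel with crossover probability $q<1/2$.
Let $F$ be the set of noise patterns on which it fails, and let $F^\alpha$ be the set of patterns within Hamming distance $\alpha n$ of $F$.
Thus $F^\alpha$ is the event that $\alpha n$ further flips can cause a failure.
If $\PP[F^\alpha]\leq 1/2$, then McDiarmid's inequality, applied to the distance from $F$, gives $\PP[F]\leq e^{-\alpha^2n/2}$.
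Conversely, for $\alpha\leq 1/2$,
\[
\PP[F^\alpha]\leq e^{h(\alpha)n}\Big(\frac{1-q}{q}\Big)^{\alpha n}\,\PP[F],
\]
where $h$ is the binary entropy function.
So a decoder has a positive error exponent exactly when it is robust to some constant fraction of additional worst-case flips.

\paragraph{Interpreting our results as an exchange of limits}
Density evolution takes $n\to\infty$ before $t\to\infty$, whereas a real decoder runs for many iterations on one code.
Korada and Urbanke \cite{KU11} asked whether the order of these limits matters.
Theorems~\ref{thm:main} and~\ref{thm:clipped} hold simultaneously for all $t\geq C\log n$.
In their settings, therefore, the error probability also vanishes when $t\to\infty$ first.

\subsection{Related Work}\label{sec:related}

\paragraph{Belief Propagation up to the Girth}
Richardson and Urbanke \cite{RU01} established density evolution and its concentration; see also \cite{RU08}.
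Lentmaier, Truhachev, Zigangirov and Costello \cite{LTZC05} proved doubly exponential decay on the tree when variable degrees are at least three, and deduced block error probability $\exp(-n^\beta)$ on graphs of large girth.
See also \cite{JR05}.
Kudekar, Richardson and Iyengar \cite{KRI17} analyzed density evolution with clipped messages.
Our two base cases, Lemmas~\ref{lem:base} and~\ref{lem:clipped-base}, are versions of these known arguments.
On the erasure channel, exponential bounds follow from the absence of small stopping sets \cite{RU08}.

\paragraph{Decoding on Expanders}
Bit flipping corrects a linear number of errors on expanders \cite{ZP75,SS96}, and on random regular codes with $j\geq 4$ \cite{Bur08}.
The closest work to ours is that of Burshtein and Miller \cite{BM01}, who applied expansion directly to message passing, including clipped BP.
Korada and Urbanke \cite{KU11} developed such arguments further for decoders with bounded messages.
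Barg and Z\'emor \cite{BZ02} achieved capacity with a positive exponent, using a different code and iterative decoder.

Feldman, Malkin, Servedio, Stein and Wainwright \cite{FMSSW07} proved that linear programming corrects a constant fraction of errors, and noted that no corresponding bound was known for min-sum or BP.
On the Gaussian channel, linear programming with the true log-likelihood ratios has error probability at least $\exp(-O(n^\beta))$ on regular codes, for some $\beta<1$, because these codes have pseudocodewords of sublinear weight \cite{KV03}.
Theorem~\ref{thm:main} shows that BP does not share this limitation.

\paragraph{Growth of Unclipped Messages}
Work on error floors has observed that unclipped messages grow by a factor $j-1$ per iteration, and that this growth can overpower a fixed trapping set.
Butler and Siegel \cite{BS14} study this in a linearized model.
We rely on the same effect, but we must treat all sets of up to linear size at once, in the nonlinear decoder.
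Recursions that alternate sums and minima on the computation tree go back to Wiberg \cite{Wib96}, and are central to \cite{ADS09}.

\paragraph{Robust Belief Propagation}
Hopkins and Li \cite{HL24} proved that BP on a broadcast tree with strong enough signal tolerates an adversary who controls a random set of leaves.
They built on a contraction argument for random noise due to Mossel, Neeman and Sly \cite{MNS16}.
They also showed that inference survives corruptions that are spread across subtrees, and that an unrestricted adversary defeats it with a vanishing fraction of the leaves.
Robustness of BP has since been used for optimal community detection \cite{HHMRS26}.

\subsection{Overview of Proofs}\label{sec:overview}

\paragraph{Local adversaries}
Our proof is similar in outline to that of \cite{HL24}.
There, a probabilistic base case shows that the beliefs are nearly right a few levels above the leaves.
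The adversary, whose choices couple different subtrees, is then replaced by stronger local adversaries who act on each subtree separately.
Monotonicity identifies their worst choices, and the resulting worst-case deviation is shown to contract on the way up the tree.

Write $D=j-1$.
Our base case says that, after a constant number $T$ of iterations, all but a small fraction of the messages are at least $\gamma D^T$.
It fails with probability $e^{-\Omega(n)}$.
From then on the argument is deterministic.
The \emph{deficit} $z_t(e)$ is the amount by which $m_t(e)/D^t$ falls short of $\gamma$.
We give each check in the computation tree its own adversary, who forwards the worst of the incoming messages.
Up to summable errors, this gives $z_{t+1}\leq\cA z_t$, where
\begin{equation}\label{eq:A}
\cA z(e)=\frac1D\sum_{f\in N(e)}\ \max_{e'\in I(f)}z(e').
\end{equation}
The operator $\cA$ describes a game.
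A token moves along a nonbacktracking walk, chance picks each check, and the adversary picks each variable.
Then $\cA^t\one_S$ is the best probability with which the adversary can bring the token into $S$ at time $t$.

\paragraph{Contraction without independence}
In \cite{HL24} the deviation contracts in expectation over the random locations of the corruptions.
Here the locations are arbitrary, and nothing contracts at a fixed root.
Indeed, a suitable $(k-1)^{-t}$ fraction of the leaves wins the game with certainty, much as in the impossibility result of \cite{HL24}.
But a small set cannot be so well placed for many roots at once.
We therefore average over the root, and show that a fixed power of $\cA$ halves the $\ell^p$ norm of every function of small support, for a large constant $p$ (Lemma~\ref{lem:contract}).

Two known devices enter the proof.
A graph whose subgraphs have barely more edges than vertices can be covered by random forest-like subgraphs that rarely miss any given edge, as in \cite{ALNRRV12}.
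In such a subgraph a nonbacktracking walk first ascends and then descends, and we sort walks by their turning point, as in the proof of Haagerup's inequality \cite{Haa79}.

\paragraph{From contraction to correct decoding}
The support of the deficit grows with time, so we repeatedly subtract a small constant to make it small again.
These constants form a geometric series.
After $O(\log n)$ iterations every deficit is below $\gamma/2$.
We never show that the deficits tend to zero, and we do not need to, since at that point every message is large and has the right sign.

\paragraph{Unbounded channels and clipped messages}
On the Gaussian channel, a single log-likelihood ratio can be wrong by $n^{1/3}$ with probability far above $e^{-cn}$.
However, a check emits a very large message only when all its inputs are very large.
This leads to the same game with the roles of checks and variables exchanged, and the same lemma shows that very large messages die out.
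A third application of the lemma handles clipped BP.

\section{Preliminaries}\label{sec:prelim}

Throughout, all degrees are at most a constant $\Delta\geq 3$, there are at most $\Delta n$ checks, and $n\geq 2$.
Logarithms are natural unless marked otherwise.
For a function $z$ on the edges, $\|z\|_p=(\sum_e|z(e)|^p)^{1/p}$.
An empty maximum is $0$ and an empty minimum is $+\infty$.

\paragraph{Symmetry}
Changing the signs of the $L_v$ on the support of a codeword changes the signs of the messages at those variables, and nothing else.
This holds for all three decoders, and the channel and the class of adversaries respect the same symmetry.
So we assume that the zero codeword is sent.
All messages then lie in $(-\infty,+\infty]$, and positive means correct.
We have $\EE e^{-L/2}\leq 1$, since this is the Bhattacharyya parameter of the channel.

\begin{claim}[Proof in Appendix~\ref{sec:deferred}]\label{claim:check}
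Let a BP or min-sum check compute $u$ from $m_1,\dots,m_r$, where $r<\Delta$. Then
\begin{enumerate}
\item[(i)] $|u|\leq\min_i|m_i|$ and $u\geq\min\{0,\min_i m_i\}$;
\item[(ii)] $u\geq\min_i m_i-\log\Delta$;
\item[(iii)] $e^{-u/2}\leq\sum_i e^{-m_i/2}$.
\end{enumerate}
\end{claim}

\paragraph{Walks and computation trees}
A \emph{walk of $s$ steps} from an edge $e_0$ is a sequence $(e_0,f_1,e_1,\dots,f_s,e_s)$ with $f_i\in N(e_{i-1})$ and $e_i\in I(f_i)$.
At most $\Delta^{2s}$ such walks start at a given edge, and at most $\Delta^{2s}$ end there.
Unrolling \eqref{eq:bp} expresses $m_t(e)$ on the \emph{computation tree} formed by the walks of at most $t$ steps from $e$.
In particular, one value $L_v$ affects at most $\Delta^{2t+2}$ of the messages $m_t(e)$.

\begin{definition}\label{def:standard}
A sequence of random Tanner graphs is a \emph{standard ensemble} if it has two properties.
\begin{enumerate}
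\item[(E1)] For some constant $C_0$, any $r\leq n/C_0$ prescribed pairs of sockets are all matched with probability at most $(C_0/n)^r$.
\item[(E2)] There is a Galton--Watson tree, with finitely many types of variable-to-check edges, whose first $t$ levels give the limit in probability of the empirical distribution of depth-$t$ computation trees, for every $t$.
\end{enumerate}
\end{definition}

Regular and irregular ensembles are standard, with a single type \cite{RU08}.
So is Gallager's original ensemble, which is built from $j$ independent permutations.
The \emph{tree message} $\widehat m_t$ is the message computed on the Galton--Watson tree from independent copies of $L$.
Let $b_t$ be the maximum of $\EE e^{-\widehat m_t/2}$ over the type of the root edge.
The Bhattacharyya parameter of a symmetric channel is at most twice the square root of its error probability \cite{RU08}.
Hence $b_t\to0$ whenever the channel is below threshold.

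\begin{definition}
A Tanner graph is \emph{$(\eps,\delta)$-sparse} if every set $U$ of at most $\delta n$ vertices spans at most $(1+\eps)|U|$ edges.
\end{definition}

The next two facts are standard, and we include their proofs for completeness.

\begin{claim}[Proof in Appendix~\ref{sec:deferred}]\label{claim:sparse}
For every standard ensemble and every $\eps\in(0,1)$, there is $\delta>0$ such that the graph is $(\eps,\delta)$-sparse with probability $1-o(1)$.
\end{claim}

\begin{claim}[Proof in Appendix~\ref{sec:deferred}]\label{claim:transfer}
Fix a standard ensemble, a channel, and either BP or clipped BP.
Fix $T$, a real number $y$, and $\eta>0$, and suppose that $\PP[\widehat m_T<y]\leq\eta/(4\Delta)$ for every type.
There are $c,\alpha>0$ such that the following holds with probability $1-o(1)$ over the graph.
With probability at least $1-e^{-cn}$ over the channel, at most $\eta n$ edges have $m_T(e)<y$, even after an adversary overwrites $\alpha n$ of the inputs.
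\end{claim}

\section{Unclipped belief propagation}\label{sec:unclipped}

In this section every variable has degree $j\geq3$, and $D=j-1$.
We prove the following statement, which contains Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:general}
Fix a standard ensemble with variable degree $j\geq 3$, a channel below its threshold, and $\Lambda>0$.
Suppose that $L$ is bounded below, or that $\EE e^{s|L|}<\infty$ for some $s>0$ and all checks have degree at least $3$.
Then the conclusion of Theorem~\ref{thm:main} holds.
\end{theorem}

The proof has two parts.
The base case says that typical messages grow at the full rate $D^T$.
It is important that $\gamma$ does not depend on $T$.

\begin{lemma}\label{lem:base}
Below threshold, there is $\gamma>0$ such that $\PP[\widehat m_T<\gamma D^T]\leq e^{-\gamma D^T/2}$ for every type and all sufficiently large $T$.
\end{lemma}

The second part is deterministic.
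Call an input $(L_v)\in(-\infty,\infty]^n$ \emph{$M$-moderate} if
\begin{enumerate}
\item[(a)] $L_v\geq-M$ for all $v$; or
\item[(b)] $\sum_v|L_v|\leq Mn$, and all checks have degree at least $3$.
\end{enumerate}

\begin{lemma}\label{lem:finish}
There is $\eps=\eps(\Delta)>0$ such that, for all $\delta,M,\gamma>0$, there are $T_1,\eta,C>0$ with the following property.
Run BP or min-sum on an $(\eps,\delta)$-sparse graph with an $M$-moderate input.
Suppose that for some $T\geq T_1$, all but $\eta n$ edges satisfy $m_T(e)\geq\gamma D^T$.
Then the decoder is correct at every time $t\geq T+C\log n$.
\end{lemma}

We first deduce the theorems from these lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Take $\eps$ from Lemma~\ref{lem:finish}, $\delta$ from Claim~\ref{claim:sparse}, and $\gamma$ from Lemma~\ref{lem:base}.
If $L$ is bounded below, then the corrupted input satisfies (a) for a constant $M$.
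Otherwise let $M_0=(1+\log\EE e^{s|L|})/s$.
By Markov's inequality, $\sum_v|L_v|\leq M_0n$ except with probability $e^{-n}$, and then the corrupted input satisfies (b) with $M=M_0+\Lambda$.

Lemma~\ref{lem:finish} now provides $T_1$ and $\eta$.
By Lemma~\ref{lem:base}, there is a constant $T\geq T_1$ with $\PP[\widehat m_T<\gamma D^T]\leq\eta/(4\Delta)$ for every type.
Claim~\ref{claim:transfer}, with $y=\gamma D^T$, supplies $\alpha$ and verifies the remaining hypothesis of Lemma~\ref{lem:finish}, except with probability $e^{-\Omega(n)}$ over the channel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:worst}]
The inputs are $\pm\lambda$ with $\lambda=\log\frac{1-q}{q}$, so they are $\lambda$-moderate.
If there are no errors, regularity implies that all messages at time $T$ equal one number $x_T$.
For min-sum, $x_T\geq\lambda D^T$, and we put $\gamma=\lambda$.
For BP, induction on \eqref{eq:bp} shows that $|\widehat m_T|\leq x_T$ for every choice of input signs.
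By Lemma~\ref{lem:base}, $\widehat m_T\geq\gamma D^T$ with positive probability when $T$ is large.
So in both cases $x_T\geq\gamma D^T$ for all large $T$.

Take $\delta$ from Claim~\ref{claim:sparse} and $T_1,\eta$ from Lemma~\ref{lem:finish}, and fix a large $T\geq T_1$.
Put $\alpha=\eta\Delta^{-2T-2}$.
Any $\alpha n$ errors change at most $\eta n$ messages at time $T$, so Lemma~\ref{lem:finish} applies.
\end{proof}

\subsection{Base case: the first $T$ iterations}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
Given the first level of the Galton--Watson tree, the subtrees below it are independent.
Claim~\ref{claim:check}(iii) therefore gives
\[
b_{t+1}\leq \EE e^{-L/2}\cdot(\Delta b_t)^D\leq(\Delta b_t)^D.
\]
Since $D\geq2$, it follows that $\Delta^2b_{t+1}\leq(\Delta^2b_t)^D$.
Choose $T_0$ with $\Delta^2b_{T_0}\leq1/e$, and put $\gamma=D^{-T_0}$.
Then $b_T\leq e^{-\gamma D^T}$ for all $T\geq T_0$.
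By Markov's inequality, $\PP[\widehat m_T<\gamma D^T]\leq e^{\gamma D^T/2}b_T\leq e^{-\gamma D^T/2}$.
\end{proof}

\subsection{Contraction against local adversaries}

Once the local adversaries have fixed their choices, the token performs a random walk.
All we need to know about this walk is that chance keeps intervening.

\begin{definition}
A \emph{spread strategy} of length $\ell$ assigns to each edge $e$ a measure $\mu_e$, of total mass at most one, on the walks of $\ell$ steps from $e$.
We require that, for each $s\leq\ell$, the walks with any prescribed first $s$ steps have total mass at most $2^{-\lfloor s/3\rfloor}$.
Its operator is $Pz(e)=\int z(e_\ell)\,d\mu_e$.
\end{definition}

The next lemma assumes only that the degrees are at most $\Delta$.

\begin{lemma}[Contraction]\label{lem:contract}
There are $p>1$, an integer $\ell$, and $\eps>0$, depending only on $\Delta$, with the following property.
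Let the graph be $(\eps,\delta)$-sparse, and put $\delta_0=\delta\Delta^{-2\ell-1}$.
For every spread strategy of length $\ell$, and every $z\geq0$ supported on at most $\delta_0n$ edges,
\[
\|Pz\|_p\leq\tfrac12\|z\|_p.
\]
\end{lemma}

\subparagraph{Proof idea:}
In a rooted tree, a nonbacktracking walk ascends for some number $a$ of steps and then descends.
There is only one way to ascend, so a long ascent is unlikely.
The descent can be recovered from its endpoint, so few walks with a short ascent end at a given edge.
A large $p$ lets us trade one bound against the other.

\begin{proof}
Let $p=1+6\log_2\Delta$.
Choose $\ell$ so that
\begin{equation}\label{eq:ell}
4(\ell+1)\big(\Delta^22^{-\ell/3}\big)^{1/p}\leq\tfrac12,
\end{equation}
and put $\eps=1/(4\ell)$.
Only walks that end in the support of $z$ contribute to $Pz$, and we discard all others.
Let $U$ be the set of vertices within distance $2\ell$ of some $v(e)$ with $z(e)>0$.
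Then $|U|\leq\Delta^{2\ell+1}\delta_0n=\delta n$.
In each remaining walk, the edges $f_1,e_1,\dots,f_\ell,e_\ell$ are spanned by $U$.

\emph{A random orientation.}
By sparsity, any set $F$ of edges spanned by $U$ has at least $|F|/(1+\eps)$ endpoints.
By the max-flow min-cut theorem, each of these edges can therefore divide a weight $1/(1+\eps)$ between its two endpoints so that no vertex receives more than $1$.
This is a fractional matching in the bipartite incidence graph between edges and vertices.
It is thus a convex combination of matchings.
Draw a matching from this combination, and say that a vertex \emph{owns} the edge matched to it.
Each vertex owns at most one edge, and each edge spanned by $U$ is owned with probability $1/(1+\eps)$.

Call a walk \emph{intact} if $f_1,e_1,\dots,f_\ell,e_\ell$ are all owned.
Each walk is intact with probability at least $1-2\ell\eps=1/2$.
If $Q$ denotes the part of $P$ contributed by intact walks, then
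\begin{equation}\label{eq:PQ}
Pz\leq2\,\EE[Qz]\quad\text{pointwise.}
\end{equation}

\emph{Ascent and descent.}
Fix the matching.
A walk crosses each $f_i$ from its variable to its check, and each $e_i$ from its check to its variable.
In an intact walk, call an edge \emph{ascending} if it is owned by the vertex being left, and \emph{descending} if it is owned by the vertex being entered.
After a descending edge, the walk leaves the owner of that edge along a different edge, which must again be descending.
So the ascending edges form a prefix of $f_1,e_1,\dots,f_\ell,e_\ell$.
Let $a\in\{0,\dots,\ell\}$ be the number of steps in which both edges ascend, and split $Q=\sum_aQ_a$ according to this number.

Given $e_0$, the first $a$ steps of a walk in $Q_a$ are determined, because each vertex owns at most one edge.
Since the strategy is spread, every row of $Q_a$ sums to at most
\[
R_a=2^{1-a/3}.
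\]

Now fix the last edge $e_\ell$ instead.
If $a<\ell$, then $e_{a+1}$ and all later edges are descending.
Going backwards from $e_\ell$, each of these edges is the one owned by the vertex we have just reached, so they are all determined.
There are at most $\Delta^{2a+2}$ choices for the rest of the walk, including $e_0$.
This count is also an upper bound when $a=\ell$.
Each complete walk has mass at most $2^{1-\ell/3}$, so every column of $Q_a$ sums to at most
\[
S_a=\Delta^{2a+2}\,2^{1-\ell/3}.
\]

By H\"older's inequality applied to each row, and our choice of $p$,
\[
\|Q_az\|_p^p\leq R_a^{p-1}S_a\|z\|_p^p
=2^p\Delta^22^{-\ell/3}\big(\Delta^22^{-(p-1)/3}\big)^a\|z\|_p^p
=2^p\Delta^22^{-\ell/3}\|z\|_p^p.
\]
Take $p$-th roots, sum over $a$, and apply \eqref{eq:PQ} and \eqref{eq:ell}.
\end{proof}

We fix these values of $p,\ell,\eps$ for the rest of the paper, and assume from now on that the graph is $(\eps,\delta)$-sparse.
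Recall $\cA$ from \eqref{eq:A}.
When all checks have degree at least $3$, we also define
\[
\cB z(e)=\max_{f\in N(e)}\ \frac1{|I(f)|}\sum_{e'\in I(f)}z(e').
\]
On nonnegative functions, both operators are monotone and subadditive, and neither increases $\|\cdot\|_\infty$.
Each increases $\|\cdot\|_p$ by a factor of at most $\Delta^{2/p}\leq2$.

Given $z\geq0$, expand $\cA^\ell z$ or $\cB^\ell z$ and fix a maximizer in every maximum.
The result is $Pz$ for a strategy in which each step includes a uniform choice among at least two options.
This strategy is spread, so
\begin{equation}\label{eq:half}
\|\cA^\ell z\|_p\leq\tfrac12\|z\|_p
\quad\text{and}\quad
\|\cB^\ell z\|_p\leq\tfrac12\|z\|_p
\qquad\text{if $z$ is supported on at most $\delta_0n$ edges.}
\end{equation}
For $\cA$ we need a bound with no restriction on the support.

\begin{lemma}\label{lem:sup}
For every $z\geq0$ and $t\geq0$,
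\[
\|\cA^tz\|_\infty\leq2\Big((\delta_0n)^{-1/p}+2^{-t/\ell}\Big)\|z\|_p.
\]
\end{lemma}

\begin{proof}
Put $w_0=z$, and define
\[
\theta_i=(\delta_0n)^{-1/p}\|w_i\|_p,\qquad w_{i+1}=\cA^\ell\big((w_i-\theta_i)_+\big).
\]
By Markov's inequality, $(w_i-\theta_i)_+$ is supported on at most $\delta_0n$ edges.
So \eqref{eq:half} gives $\|w_i\|_p\leq2^{-i}\|z\|_p$ for all $i$.
Also $\cA^\ell w_i\leq\theta_i+w_{i+1}$.
By induction,
\[
\cA^{i\ell}z\leq\theta_0+\dots+\theta_{i-1}+w_i\leq\big(2(\delta_0n)^{-1/p}+2^{-i}\big)\|z\|_p.
\]
Take $i=\lfloor t/\ell\rfloor$.
The remaining applications of $\cA$ do not increase $\|\cdot\|_\infty$.
\end{proof}

\subsection{Very large messages}

Next we bound how wrong a message can be, outside an exceptional set that shrinks geometrically.

\begin{lemma}\label{lem:cap}
There are $A,C_1>0$ and $\rho<1$, depending only on $\Delta,\delta,M$, such that the following holds for every $M$-moderate input.
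There are edge sets $H_t$ with $\|\one_{H_t}\|_p\leq C_1\rho^tn^{1/p}$ such that, for every $t\geq 0$ and $e\notin H_{t+1}$,
\[
L_{v(e)}\geq-A(3/2)^t
\qquad\text{and}\qquad
u_t(f)\geq-3AD^t\quad\text{for all }f\in N(e).
\]
\end{lemma}

\begin{proof}
Given $A$, let $a_0=A$ and $a_{t+1}=Da_t+A(3/2)^t$.
Since $D\geq 2$,
\[
a_t/D^t\leq A+\frac A2\sum_{s\geq0}(3/4)^s=3A.
\]
In case (a), take $A=M$ and $H_t=\emptyset$.
Claim~\ref{claim:check}(i) and induction show that all $m_t(e)$ and $u_t(f)$ are at least $-a_t$.

In case (b), let $H_0=\{e:|L_{v(e)}|>A\}$.
Put $e$ in $H_{t+1}$ if $|L_{v(e)}|>A(3/2)^t$, or if $I(f)\subseteq H_t$ for some $f\in N(e)$.
We claim that $|m_t(e)|\leq a_t$ for all $e\notin H_t$.
This holds for $t=0$.
If it holds at time $t$ and $e\notin H_{t+1}$, then each $f\in N(e)$ has an input outside $H_t$.
So $|u_t(f)|\leq a_t$ by Claim~\ref{claim:check}(i), and $|m_{t+1}(e)|\leq a_{t+1}$.
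This proves the claim, together with the two inequalities in the lemma.

It remains to bound $h_t=n^{-1/p}\|\one_{H_t}\|_p$.
Let $g_t(e)$ be the indicator that $|L_{v(e)}|>A(3/2)^t$.
Then
\[
\one_{H_{t+1}}\leq g_t+\cB\one_{H_t}.
\]
Put $\sigma=(\Delta M/A)^{1/p}$ and $r=(2/3)^{1/p}$.
By (b), $h_0\leq\sigma$ and $\|g_t\|_p\leq\sigma r^tn^{1/p}$.
Hence $h_{t+1}\leq2h_t+\sigma r^t$.
Moreover, subadditivity and \eqref{eq:half} give
\begin{equation}\label{eq:h}
h_{t+\ell}\leq\tfrac12h_t+2^\ell\sigma r^t\qquad\text{whenever }h_t^p\leq\delta_0.
\end{equation}
Choose $A$ so large that $2^{\ell+1}\sigma\leq\delta_0^{1/p}$.
By induction, $h_{i\ell}\leq2^{\ell+1}\sigma$ for all $i$, so \eqref{eq:h} applies at every multiple of $\ell$.
It follows that $h_{i\ell}$ decays geometrically in $i$.
The one-step bound extends this decay to all $t$.
\end{proof}

\subsection{Finishing the decoding}

\begin{proof}[Proof of Lemma~\ref{lem:finish}]
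Take $A,C_1,\rho$ and $H_t$ from Lemma~\ref{lem:cap}, increasing $\rho$ if necessary so that $\rho\geq2^{-1/\ell}$.
Put $B=\gamma+3A$, and define the truncated deficit
\[
z_t(e)=\min\big\{(\gamma-m_t(e)/D^t)_+,\ B\big\}.
\]
Let $e\notin H_{t+1}$ and $f\in N(e)$.
We claim that
\[
u_t(f)\geq D^t\Big(\gamma-\max_{e'\in I(f)}z_t(e')\Big)-\log\Delta.
\]
If the maximum is less than $B$, then every $e'\in I(f)$ has $m_t(e')\geq D^t(\gamma-z_t(e'))$, and Claim~\ref{claim:check}(ii) applies.
If the maximum equals $B$, then Lemma~\ref{lem:cap} gives $u_t(f)\geq-3AD^t=D^t(\gamma-B)$.

Summing over the $D$ edges $f\in N(e)$, we obtain
\[
m_{t+1}(e)\geq D^{t+1}\big(\gamma-\cA z_t(e)\big)-D\log\Delta-A(3/2)^t.
\]
Put $\kappa_t=(A+\log\Delta)(3/4)^t$.
Then, on all edges,
\[
z_{t+1}\leq\cA z_t+\kappa_t+B\one_{H_{t+1}}.
\]
Iterating from time $T$ and using subadditivity gives
\[
z_t\leq\cA^{t-T}z_T+\sum_{s\geq T}\kappa_s+B\sum_{s=T+1}^t\cA^{t-s}\one_{H_s}.
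\]
By hypothesis $\|z_T\|_p\leq B(\eta n)^{1/p}$, and we may assume that $\eta\leq1$.
Applying Lemma~\ref{lem:sup} to each term yields
\[
\|z_t\|_\infty\leq
\left[2B\delta_0^{-1/p}\Big(\eta^{1/p}+C_1\sum_{s>T}\rho^s\Big)+\sum_{s\geq T}\kappa_s\right]
+2Bn^{1/p}\big(1+C_1(t-T)\big)\rho^{t-T}.
\]
Choose $\eta$ small and $T_1$ large, so that the bracket is at most $\gamma/4$ for every $T\geq T_1$.
Choose $C$ so that the last term is at most $\gamma/4$ whenever $t-T\geq C\log n$.
For all such $t$, every edge has $z_t(e)\leq\gamma/2<B$, and hence $m_t(e)\geq\gamma D^t/2$.

Finally, $L_v\geq-Mn$ in both cases (a) and (b).
By Claim~\ref{claim:check}(ii),
\[
L_v+\sum_{f:\,v(f)=v}u_t(f)\geq-Mn+j\big(\gamma D^t/2-\log\Delta\big).
\]
After increasing $C$, the right side is positive for all $t\geq C\log n$.
\end{proof}

\section{Clipped belief propagation}\label{sec:clipped}

We prove Theorem~\ref{thm:clipped} for every standard ensemble whose variable degrees are at least $3$.
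In this section $m_t$ denotes the messages of $(A,K)$-clipped BP.
We assume that $K\geq4A$ and $A\geq6\log\Delta$, so that
\begin{equation}\label{eq:K}
A+2\log\Delta\leq K/3.
\end{equation}
Call an edge \emph{weak} at time $t$ if $m_t(e)<K$, and let $W_t$ be the set of weak edges.
Again there is a base case and a contraction step.

\begin{lemma}\label{lem:clipped-base}
Below threshold, for all sufficiently large $A$ and all $K\geq 4A$, there is $T$ such that the clipped tree message at time $T$ is less than $K$ with probability at most $18\Delta^2e^{-K/2}$, for every type.
\end{lemma}

\begin{proof}
Define $b_t'$ like $b_t$, using the clipped tree messages.
Choose $T_0$ with $b_{T_0}\leq1/(8\Delta^2)$.
As $A,K\to\infty$, the clipped tree message at time $T_0$ converges pointwise to the unclipped one.
By Claim~\ref{claim:check}(i), it is at least $\sum_w\min\{L_w,0\}$, where $w$ ranges over the boundedly many variables of the tree.
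Since $\prod_w(1+e^{-L_w/2})$ is integrable, dominated convergence gives $b'_{T_0}\leq1/(4\Delta^2)$ for large $A$.
We may also assume that $e^{-K/2}\leq1/(8\Delta^2)$.

The clipped channel value $L'$ satisfies $\EE e^{-L'/2}\leq2$.
Let $m^\circ$ be the tree message at time $t+1$ just before it is clipped.
It includes at least two check messages.
So if $\Delta b_t'\leq1$, Claim~\ref{claim:check}(iii) gives $\EE e^{-m^\circ/2}\leq2(\Delta b_t')^2$, and therefore
\[
b'_{t+1}\leq2(\Delta b'_t)^2+e^{-K/2}.
\]
By induction, $b'_t\leq1/(4\Delta^2)$ and $b'_{t+1}\leq b'_t/2+e^{-K/2}$ for all $t\geq T_0$.
Thus $b'_t\leq3e^{-K/2}$ for some $t\geq T_0$.
For this $t$, Markov's inequality gives
\[
\PP[m^\circ<K]\leq e^{K/2}\cdot18\Delta^2e^{-K}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:clipped-contract}
If $W_t$ is empty, then so is $W_{t+1}$, and the decoder is correct at time $t$.
If $|W_t|\leq\delta_0n$, then $|W_{t+\ell}|\leq|W_t|/2$.
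\end{lemma}

\begin{proof}
Fix an edge $e$ and a time $s$.
Call $f\in N(e)$ \emph{suspect} if $I(f)$ meets $W_s$.
If $f$ is not suspect, then $u_s(f)\geq K-\log\Delta>0$ by Claim~\ref{claim:check}(ii).
Since $|N(e)|\geq2$, inequality \eqref{eq:K} shows that $e\notin W_{s+1}$ when no $f$ is suspect.
In the same way, all decisions are positive when $W_s$ is empty.
This proves the first statement.

Suppose that $e\in W_{s+1}$ and exactly one $f\in N(e)$ is suspect.
Let $e'\in I(f)$ carry the smallest message.
Since $e$ is weak, clipping has not lowered its message, and so
\begin{equation}\label{eq:forced}
m_{s+1}(e)\geq-A+\big(m_s(e')-\log\Delta\big)+(K-\log\Delta)\geq m_s(e')+\tfrac23K.
\end{equation}

From each edge of $W_{t+\ell}$ we now run a walk backwards in time.
At each step, choose a suspect $f$ uniformly at random, and move to the edge of $I(f)$ with the smallest message.
This edge is weak at the preceding time, so the walk can always continue, and after $\ell$ steps it is in $W_t$.
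Call a step \emph{forced} if there is only one suspect.
If three consecutive steps were forced, then by \eqref{eq:forced} the message before them would be at least $-K+2K=K$, although its edge is weak.
So any three consecutive steps include a uniform choice among at least two options.

Give the edges outside $W_{t+\ell}$ the zero measure.
We have defined a spread strategy with $P\one_{W_t}=\one_{W_{t+\ell}}$.
Lemma~\ref{lem:contract} gives $|W_{t+\ell}|\leq2^{-p}|W_t|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clipped}]
Take $\delta$ from Claim~\ref{claim:sparse}.
Choose $A_0\geq6\log\Delta$ large enough for Lemma~\ref{lem:clipped-base}, and so that $18\Delta^2e^{-2A_0}\leq\delta_0/(4\Delta)$.
Apply Claim~\ref{claim:transfer} with $y=K$ and $\eta=\delta_0$.
Except with probability $e^{-cn}$ over the channel, $|W_T|\leq\delta_0n$ whatever the adversary does.
By Lemma~\ref{lem:clipped-contract}, $W_t$ becomes empty within $O(\log n)$ further iterations, and the decoder is correct from then on.
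\end{proof}

\section{Lower bounds}\label{sec:lower}

A standard coupling shows that the form of Theorem~\ref{thm:main} is best possible.
Assume that the channel is noisy, in the sense that its two output distributions are at total variation distance $1-\omega$ with $\omega>0$.

\begin{proposition}\label{prop:lower}
Let $k>j\geq2$.
On every $(j,k)$-regular graph, BP is incorrect at time $t$ with probability at least
\[
\tfrac12\,\omega^{\min\{n,\,k^{2t+3}\}}.
\]
In particular, its error probability is at least $e^{-O(n)}$, and error probability $e^{-\Omega(n)}$ requires $t=\Omega(\log n)$.
If $j=2$, then every decoder errs on some codeword with probability at least $n^{-O(1)}$.
\end{proposition}

\begin{proof}
There are fewer checks than variables, so two codewords differ at some variable $v$.
The decision about $v$ at time $t$ depends on $N\leq\min\{n,k^{2t+3}\}$ channel outputs.
We can couple the two transmissions so that these outputs all agree with probability at least $\omega^N$.
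On this event, the decision is wrong in one of the two.
By symmetry, the error probability of BP does not depend on the codeword, which gives the first bound.

If $j=2$, view the variables as the edges of a $k$-regular multigraph on the checks.
Since $k\geq3$, this graph has a cycle of length $O(\log n)$, which is a codeword.
Couple its transmission with that of the zero codeword, using identical outputs outside the cycle.
All outputs then agree with probability at least $\omega^{O(\log n)}$.
\end{proof}

\appendix

\section{Deferred proofs}\label{sec:deferred}

\begin{proof}[Proof of Corollary~\ref{cor:capacity}]
We use the following theorem of Kudekar, Richardson and Urbanke \cite{KRU13}.
For every binary-input memoryless symmetric channel and every $R$ below its capacity, there is a spatially coupled ensemble of design rate at least $R$ for which the error probability under density evolution tends to zero at every position.
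The degrees, the number of positions and the coupling width of this ensemble are constants, and all its variables have the same degree $j\geq3$.

At each position, the edges are attached uniformly at random to $\Theta(n)$ check sockets, so (E1) holds.
Property (E2) is the local limit on which density evolution for this ensemble is defined, with the position of a variable as the type.
So the ensemble is standard.
If the channel has finitely many outputs, then $L$ is bounded below, and Theorem~\ref{thm:general} applies.
That case of the theorem permits the checks of small degree that occur at the boundary.
For a general channel, apply Section~\ref{sec:clipped}.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:check}]
If $r=0$, then $u=+\infty$ and there is nothing to prove.
Otherwise $|u|\leq\min_i|m_i|$ holds by definition for min-sum, and because $|\tanh|\leq1$ for BP.
If $u<0$, then some $m_i$ is negative, and $u\geq-|m_i|=m_i$.
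This proves (i).

Parts (ii) and (iii) both follow from
\[
e^{-u}\leq\sum_ie^{-m_i}.
\]
For min-sum, or if some $m_i\leq0$, we have $u\geq\min_im_i$ and this inequality is immediate.
For BP with two positive inputs,
\[
e^{-u}=\frac{e^{-m_1}+e^{-m_2}}{1+e^{-m_1-m_2}}\leq e^{-m_1}+e^{-m_2},
\]
and $u$ is positive.
The general case follows by combining the inputs one at a time.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:sparse}]
A set of $s$ vertices that violates sparsity spans at least $r=\lfloor(1+\eps)s\rfloor+1$ edges.
Here $r\leq 2s$ and $r-s\geq\max\{1,\eps s\}$.
There are at most $2\Delta n$ vertices.
For $s\leq n/(2C_0)$, property (E1) bounds the expected number of violating sets of size $s$ by
\[
\binom{2\Delta n}{s}\binom{\Delta^2s^2}{r}\Big(\frac{C_0}{n}\Big)^r
\leq\Big(\frac{2e\Delta n}{s}\Big)^s\Big(\frac{eC_0\Delta^2s}{n}\Big)^r
\leq C_2^s\Big(\frac sn\Big)^{\max\{1,\eps s\}},
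\]
where $C_2$ depends only on $C_0$ and $\Delta$.
Choose $\delta\leq1/(2C_0)$ with $C_2\delta^\eps\leq1/2$.
For $s\leq\delta n$ the bound is at most $2^{-s}$, and for each fixed $s$ it tends to zero as $n\to\infty$.
By dominated convergence, its sum over $s\leq\delta n$ tends to zero.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:transfer}]
By (E1), the expected number of cycles of any fixed length is $O(1)$.
So with probability $1-o(1)$, all but $o(n)$ edges have a depth-$T$ computation tree with no repeated variable.
Let $Y$ be the number of edges with $m_T(e)<y$ before the adversary acts.
There are at most $\Delta n$ edges.
By (E2), with probability $1-o(1)$ over the graph, the expectation of $Y$ over the channel is at most $\eta n/3$.

Changing one input changes $Y$ by at most $\Delta^{2T+2}$.
By McDiarmid's inequality, $Y\leq2\eta n/3$ except with probability $e^{-cn}$, where $c=2\eta^2/(9\Delta^{4T+4})$.
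With $\alpha=\eta\Delta^{-2T-2}/3$, the adversary adds at most $\eta n/3$ further edges.
\end{proof}

\end{document}
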